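\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \eps {\varepsilon}
\def \Q {\mathcal Q}
\def \M {\mathcal M}

\begin{document}

\title{How Many Random Points Determine \\ the Volume of a Convex Set?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K \subset \RR^n$ be an unknown convex body, of which we see only
independent, uniformly distributed points. We prove that the least
number $N$ of points from which the volume of $K$ can be estimated up
to a constant factor satisfies
$$ \exp \left( c \sqrt{n \log n} \right) \, \leq \, N \, \leq \,
   \exp \left( C \sqrt{n} \log n \right), $$
where $c, C > 0$ are universal constants. Thus
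$N = \exp(n^{1/2+o(1)})$. In particular, subexponentially many points
determine the volume, although they do not determine the body, even
roughly. The transition is abrupt: $\exp(c\sqrt{n})$ points leave the
volume uncertain by a factor of $\exp(c \sqrt{n})$, while
$\exp(C \sqrt{n} \log n)$ points give it with relative error $1/n$.
The dependence on the accuracy is also obtained.
\end{abstract}

\section{Introduction}
\label{section1}

Suppose that someone picks an ellipsoid in $\RR^n$, and reveals to us
only a list of independent random points, distributed uniformly in
it. Its volume is then easy to estimate. It equals a known constant
times the square root of the determinant of the covariance matrix,
and polynomially many points approximate this matrix well. The same
method handles parallelepipeds, simplices, and the affine images of
any other body that is known in advance.

\smallskip Now suppose that we are told only that the set is convex.
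The natural estimate is the volume of the convex hull of the points.
In high dimension it performs very badly: for the Euclidean ball, the
convex hull captures half of the volume only after
$n^{(1/2+o(1))n}$ points have been drawn (see \cite{BCGTT}). The
purpose of this paper is to locate the true number of points needed
for a general convex set, between these two extremes.

\smallskip A convex body is a compact, convex set with a non-empty
interior. An estimator based on $N$ points is a measurable function
$V : (\RR^n)^N \rightarrow (0,\infty)$. We say that $V$ has accuracy
$\eps > 0$ if for every convex body $K \subset \RR^n$,
$$ Prob \left\{ e^{-\eps} \leq \frac{V(X_1,...,X_N)}{Vol(K)} \leq
   e^{\eps} \right\} \geq \frac{2}{3}, $$
where $X_1,...,X_N$ are independent and uniform in $K$. Write
$N(n,\eps)$ for the least $N$ for which such an estimator exists. No
restriction is placed on the time needed to compute $V$.

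\begin{theorem} There are universal constants $c, C > 0$ such that for
all $n \geq C$,
$$ e^{c \sqrt{n \log n}} \leq N(n,1) \leq N(n,1/n) \leq
   e^{C \sqrt{n} \log n}. $$
More generally, let $e^{-cn} \leq \eps \leq 1$ and set
$k = \log(n/\eps)$. Then
\begin{equation}
 c \sqrt{nk} \, \leq \, \log N(n,\eps) \, \leq \,
 C \sqrt{nk \log (n/k)}. \label{eq_main}
\end{equation}
\label{thm_main}
\end{theorem}

The two sides of (\ref{eq_main}) differ by a factor of order at most
$\sqrt{\log n}$, which we have not been able to remove. With slightly
fewer points than in Theorem \ref{thm_main}, even a very crude
estimate is impossible.

\begin{theorem} Let $n \geq C$ and $n \leq N \leq e^{c\sqrt{n}}$. Then
no estimator based on $N$ points has accuracy $cn / \log N$. Here,
$c, C > 0$ are universal constants. \label{thm_few}
\end{theorem}

For instance, polynomially many points leave the volume uncertain by a
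factor of $\exp(c n / \log n)$, with $c$ depending on the degree of
the polynomial. This is close to the truth. By the solution of the
slicing problem \cite{KL}, the covariance matrix determines the volume
up to a factor of $\exp(Cn)$.

\smallskip One might expect an estimator to find the body first and
its volume afterwards. One might also expect Theorem \ref{thm_main} to
extend to log-concave densities $f$, with the entropy
$-\int f \log f$ in the role of $\log Vol(K)$. Our third theorem shows
that both of these tasks are much harder.

\begin{theorem} There are universal constants $c, C > 0$ with the
following property. Let $n \geq C$ and $n \leq N \leq e^{cn}$.
\begin{enumerate}
\item[(i)] No procedure produces, for every convex body $K$, from $N$
uniform points in $K$, a set $\hat{K}$ that satisfies
$Vol(\hat{K} \triangle K) \leq Vol(K)/2$ with probability at least
$2/3$.
\item[(ii)] No procedure estimates the entropy of every log-concave
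density on $\RR^n$, from $N$ independent samples, within an additive
error of $cn/\log N$ with probability at least $2/3$.
\end{enumerate} \label{thm_shape}
\end{theorem}

When one may test whether a chosen point belongs to $K$, the volume
can be approximated in randomized polynomial time, as was discovered
by Dyer, Frieze and Kannan \cite{DFK}. The question of what can be
done with random points alone goes back to Lov\'asz (see
\cite{eldan}). The closest work to ours is that of Eldan
\cite{eldan}. He proved that polynomially many points are not enough,
and in fact that $\exp(n^{\kappa})$ points do not determine the volume
up to a factor of $\exp(n^{\kappa})$, for a small constant
$\kappa > 0$. This left open the order of growth of $N(n,1)$, and in
particular whether it is subexponential. We know of no earlier upper
bound of the form $e^{o(n)}$. Theorems \ref{thm_main} and
\ref{thm_few} show that the supremum of the admissible exponents
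$\kappa$ is exactly $1/2$. The regime where $n$ is fixed and
$\eps \rightarrow 0$ is treated by Baldin and Rei\ss{} \cite{BR}.
Goyal and Rademacher \cite{GR} proved a lower bound of
$\exp(c\sqrt{n})$ for learning the body itself; Theorem
\ref{thm_shape} is included mainly for the contrast with Theorem
\ref{thm_main}.

\smallskip Our lower bounds share a thin-shell picture with Klartag's proof of the central
limit theorem for convex sets \cite{klartag}. There, a limited view of
a convex body, namely a random low-dimensional marginal, is shown to
be close to its average over rotations. The averaged object is simple,
because convexity confines a radial density to a thin spherical shell
and reduces its study to calculus in one variable. A very small
convolution, harmless by convexity, turns weak approximation into
approximation in total variation. In the present paper the limited
view is a finite sample.

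\smallskip For the lower bounds we construct random convex bodies
whose samples are close, in total variation, to samples from a radial
density. Such a sample stays in a thin shell, so only the radial
profile inside that shell can be observed. We arrange for two profiles
to be exactly proportional in the shell. The constant of
proportionality is then invisible, and it is essentially the ratio of
the volumes. The plan of removing a Poisson family of caps and
matching the expected profiles is due to Eldan \cite{eldan}, and caps
of measure $\exp(-\sqrt{n})$ appear in Nazarov's example
\cite{nazarov}. What we add is a family of curved cuts that realizes
any sufficiently steep log-convex profile, and a direct comparison of
the joint densities.

\smallskip For the upper bound we average as well, but only slightly.
We write $K$ as the image of gaussian space under Knothe's map, and
apply to this map the Ornstein--Uhlenbeck average at a small time $s$.
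The image stays in $K$ by convexity, and it still fills an $e^{-2ns}$
fraction of $K$. On the other hand, the averaged map is nearly a
polynomial of degree about $1/s$. After a small convolution we obtain
the following statement, in which $D^n$ is the Euclidean unit ball.

\begin{theorem} Let $n \geq 2$ and $0 < s, \delta \leq 1/2$. Denote
$L = \log \frac{30 n^2}{s \delta}$ and $d = \lceil L/s \rceil$. Then
there is a finite family $\Q$ of probability densities on $\RR^n$,
with
$$ \log \# \Q \leq n L \binom{n+d}{d}, $$
such that for any convex body $K$ with $D^n \subset K \subset 10 n D^n$
there exists $q \in \Q$ for which
$$ \int_K \min \left\{ q(x), \frac{e^{4ns}}{Vol(K)} \right\} dx
   \geq 1 - \delta. $$ \label{thm_core}
\end{theorem}

In words, every convex body has a core of relative volume
$e^{-O(ns)}$ with a short description. About $e^{O(ns)}$ points are
needed in order to hit the core, and about $\binom{n+d}{d}$ points in
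order to select it from $\Q$. These costs balance when $s$ is close to
$1/\sqrt{n}$. Hermite expansions of degree $\sqrt{n}$ were used by
Klivans, O'Donnell and Servedio \cite{KOS} for learning convex sets
with respect to a known gaussian measure. Here no reference measure is
given, and we expand a map into the body rather than its
characteristic function.

\smallskip Theorem \ref{thm_core} and the upper bound are proved in
Section \ref{section3}. The random bodies are constructed in Section
\ref{section4}, and the lower bounds are deduced in Section
\ref{section5}. The letters $c, C, c^{\prime}$ etc.\ stand for positive
universal constants, whose values may change from line to line. We
write $|\cdot|$ for the Euclidean norm, $\sigma$ for the uniform
probability measure on the sphere $S^{n-1}$, and
$d_{TV}(\mu,\nu) = \sup_A |\mu(A) - \nu(A)|$. The last notation is
also applied to random vectors.

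\section{Some preliminaries on convex bodies, gaussians and caps}
\label{section2}

The facts in this section are standard. The first one lets us bring an
unknown body to a convenient position at a negligible cost.

\begin{lemma} Let $n \geq 2$. From $C n^4$ independent uniform points
in a convex body $K \subset \RR^n$ one may compute an invertible
affine map $A$ such that, with probability at least $9/10$,
$$ D^n \subset A(K) \subset 10 n D^n. $$ \label{lem_position}
\end{lemma}

\emph{Proof:} Let $z$ and $S$ be the empirical mean and covariance
matrix, and set $A(x) = 3 S^{-1/2}(x - z)$. An affine change of $K$
alters $A(K)$ only by an orthogonal map. We may thus assume that the
uniform measure on $K$ has mean zero and identity covariance. Then
$D^n \subset K \subset (n+1) D^n$ by \cite[Theorem 4.1]{KLS}. For $N$
points, $\EE |z|^2 = n/N$, and the squared Hilbert--Schmidt norm of
$S + z \otimes z - Id$ has expectation at most $(n+1)^4/N$. By
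Markov's inequality, with probability at least $9/10$ we have
$|z| \leq 1/2$ and $Id/2 \leq S \leq 2 Id$. The inclusions follow.
\hfill $\square$

\smallskip Let $G$ be a standard gaussian vector in $\RR^n$, and let
$\gamma_n$ be its density. For $s > 0$ the Ornstein--Uhlenbeck operator
is
$$ P_s f(x) = \EE f \left( e^{-s} x + \sqrt{1 - e^{-2s}} \, G \right). $$
It acts on vector-valued functions coordinatewise, and $P_s f$ is
smooth when $f$ is bounded and measurable. The Hermite polynomials of
degree $j$ are eigenfunctions of $P_s$ with eigenvalue $e^{-sj}$ (see
\cite{janson}). Write $\|f\|^2 = \EE |f(G)|^2$. By truncating the
Hermite expansion, we find for any $d \geq 1$ a polynomial map $F$ of
degree at most $d$ with
\begin{equation}
 \| F \| \leq \| f \| \ \ \ \text{and} \ \ \
 \| P_s f - F \| \leq e^{-sd} \| f \|. \label{eq_hermite}
\end{equation}

Let $U$ be uniform in $D^n$. Two balls of radius $s$ whose centers are
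at distance $h < 2s$ contain a common ball of radius $s - h/2$. Since
$(1 - h/(2s))^n \geq 1 - nh/(2s)$, for all $x, y \in \RR^n$,
\begin{equation}
 d_{TV}(x + sU, \, y + sU) \leq \frac{n |x-y|}{2s}. \label{eq_shift}
\end{equation}

For $n \geq 4$ and $t \geq 0$, denote the measure of a spherical cap by
$$ \Psi(t) = \sigma \{ \theta \in S^{n-1} ; \theta_1 > t \}
   = \int_t^{\infty} p(u) du, $$
where $p(u)$ is proportional to $(1-u^2)_+^{(n-3)/2}$. Then
$\Psi(0) = 1/2$. The function $\Psi$ is log-concave, because $p$ is
\cite{prekopa}. We also have the familiar bound (see \cite{ball})
\begin{equation}
 \Psi(t) \leq e^{-n t^2/2}. \label{eq_cap}
\end{equation}

\begin{lemma} Let $n \geq 4$ and $t \geq 0$.
\begin{enumerate}
\item[(i)] $\Psi(\beta t) \leq (2 \Psi(t))^{\beta}$ for all
$\beta \geq 1$.
\item[(ii)] If $1 \leq m \leq n/100$ and $\Psi(t) \geq e^{-2m}$, then
$t p(t) \leq 50 m \Psi(t)$.
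\end{enumerate} \label{lem_cap}
\end{lemma}

\emph{Proof:} The function $\log(2\Psi)$ is concave and vanishes at
zero, which gives (i). For (ii), set $t_0 = 2\sqrt{m/n} \leq 1/5$. Then
$t \leq t_0$ by (\ref{eq_cap}). For $0 \leq u \leq 2t_0$,
$$ -(\log p)^{\prime}(u) = \frac{(n-3)u}{1-u^2} \leq 4 n t_0. $$
The number $h = 1/(4nt_0)$ is at most $t_0$. Hence $p \geq p(t)/e$ on
$[t,t+h]$, and $\Psi(t) \geq h p(t)/e$. Consequently
$t p(t) / \Psi(t) \leq 4 e n t_0^2 = 16 e m \leq 50 m$.
\hfill $\square$

\section{Techniques from Knothe's proof of the Brunn--Minkowski
inequality} \label{section3}

Knothe \cite{knothe} proved the Brunn--Minkowski inequality by
averaging two triangular maps. We will average a continuum of them.
Let us first recall his construction, with a gaussian source.

\begin{lemma} Let $K \subset \RR^n$ be a convex body. There is a Borel
map $T = (T_1,...,T_n) : \RR^n \rightarrow K$ such that $T_i$ depends
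only on $x_1,...,x_i$, is differentiable in $x_i$ with
$\partial_i T_i > 0$, and
\begin{equation}
 \prod_{i=1}^n \partial_i T_i(x) = Vol(K) \, \gamma_n(x)
 \ \ \ \text{for all} \ x \in \RR^n. \label{eq_jacobian}
\end{equation} \label{lem_knothe}
\end{lemma}

\emph{Proof:} Let $K_i \subset \RR^i$ be the projection of the
interior of $K$ onto the first $i$ coordinates, and let $f_i$ be the
corresponding marginal of the uniform density on $K$. The function
$f_i$ is positive and log-concave on the open convex set $K_i$, hence
continuous there. Also $f_n = 1/Vol(K)$ on $K_n$, and we put $f_0 = 1$.
Suppose that $y = (T_1(x),...,T_{i-1}(x)) \in K_{i-1}$ is already
defined. Define $T_i(x)$ by
$$ \int_{-\infty}^{T_i(x)} \frac{f_i(y,u)}{f_{i-1}(y)} du
   = \int_{-\infty}^{x_i} \gamma_1(u) du. $$
Then $(y,T_i(x)) \in K_i$ and
$\partial_i T_i(x) = \gamma_1(x_i) f_{i-1}(y) / f_i(y,T_i(x))$. The
product of these expressions telescopes to (\ref{eq_jacobian}).
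\hfill $\square$

\smallskip The next lemma is the main point of the upper bound.

\begin{lemma} Let $K$ and $T$ be as in Lemma \ref{lem_knothe}, and let
$s > 0$. Then the random vector $(P_s T)(G)$ takes its values in $K$,
and it has a density that is bounded by $e^{2ns}/Vol(K)$.
\label{lem_average}
\end{lemma}

\emph{Proof:} Denote $R = P_s T$. The map $R$ is smooth, and $R_i$
depends only on $x_1,...,x_i$. Each value of $R$ is an average of
points of $K$, so it belongs to $K$. Fix $x \in \RR^n$ and write
$Y = e^{-s} x + \sqrt{1-e^{-2s}} \, G$. The difference quotients of
$T_i$ in the $i$-th variable are positive, so Fatou's lemma gives
$$ \partial_i R_i(x) \geq e^{-s} \, \EE \, \partial_i T_i(Y) > 0. $$
Thus the triangular map $R$ is a diffeomorphism onto its image. By the
inequalities of H\"older and Jensen, and by (\ref{eq_jacobian}),
\begin{align*}
 \det DR(x) & \geq e^{-ns} \prod_{i=1}^n \EE \, \partial_i T_i(Y)
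 \geq e^{-ns} \left( \EE \prod_{i=1}^n (\partial_i T_i(Y))^{1/n}
 \right)^n \\
 & \geq e^{-ns} \, Vol(K) \exp \left( \EE \log \gamma_n(Y) \right).
\end{align*}
Since $\EE |Y|^2 = e^{-2s} |x|^2 + (1 - e^{-2s}) n \leq |x|^2 + 2ns$,
we have $\EE \log \gamma_n(Y) \geq \log \gamma_n(x) - ns$. The density
of $R(G)$ at the point $R(x)$ is therefore
$$ \frac{\gamma_n(x)}{\det DR(x)} \leq \frac{e^{2ns}}{Vol(K)}, $$
as claimed. \hfill $\square$

\smallskip \emph{Proof of Theorem \ref{thm_core}:} Set
$\eta = s\delta/n$. The polynomial maps from $\RR^n$ to $\RR^n$ of
degree at most $d$ form a linear space of dimension
$n \binom{n+d}{d}$. By the usual volumetric bound, the ball
$\{ \|F\| \leq 10 n \}$ in this space has an $\eta$-net $\mathcal N$
with
$$ \log \# \mathcal N \leq n \binom{n+d}{d} \log \frac{30n}{\eta}
   = n L \binom{n+d}{d}. $$
Let $U$ be uniform in $D^n$ and independent of $G$. We define $\Q$ to
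be the family of the densities of the random vectors
$$ (1-s) F(G) + sU \ \ \ \ \ (F \in \mathcal N). $$

Let $D^n \subset K \subset 10nD^n$ be a convex body, and let $T$ be the
map from Lemma \ref{lem_knothe}. Then $\|T\| \leq 10n$, and
$10 n e^{-sd} \leq \eta$ by the choice of $d$. According to
(\ref{eq_hermite}), there exists $F \in \mathcal N$ with
$\| P_s T - F \| \leq 2\eta$. Let $q \in \Q$ be the corresponding
density, and let $f$ be the density of
$$ (1-s) (P_s T)(G) + sU. $$
This random vector lies in $K$, by Lemma \ref{lem_average} and since
$D^n \subset K$. Convolution does not increase the supremum of a
density, so the same lemma yields
$$ f \leq (1-s)^{-n} \frac{e^{2ns}}{Vol(K)} \leq
   \frac{e^{4ns}}{Vol(K)}. $$
We condition on $G$ and apply (\ref{eq_shift}). This shows that the
total-variation distance between $f$ and $q$ is at most
$\frac{n}{2s} \cdot 2\eta = \delta$. Hence
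$$ \int_K \min \left\{ q, \frac{e^{4ns}}{Vol(K)} \right\}
   \geq \int_{\RR^n} \min \{ q, f \} \geq 1 - \delta, $$
which is the desired inequality. \hfill $\square$

\smallskip The average over $K$ of a probability density is at most
$1/Vol(K)$, with equality when the density is supported in $K$. We may
therefore estimate $1/Vol(K)$ by the largest empirical average of a
member of $\Q$.

\smallskip \emph{Proof of the upper bound in Theorem \ref{thm_main}:}
We spend $Cn^4$ points on the map $A$ of Lemma \ref{lem_position},
apply $A$ to all subsequent points, and divide the final answer by the
absolute value of its determinant. It is thus enough to succeed with
probability $9/10$ when $D^n \subset K \subset 10nD^n$. Set
$$ \Lambda = \log \frac{n}{k}, \ \ \ \ s = \sqrt{\frac{k\Lambda}{n}},
   \ \ \ \ \delta = \frac{\eps}{4}, \ \ \ \
   \tau = \frac{\eps}{16} e^{-4ns}. $$
Our assumptions make $k/n$ smaller than any prescribed constant. In
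particular $\Lambda \geq 1$ and $1/n \leq s \leq 1/2$. Let $\Q$ be the
family from Theorem \ref{thm_core}. Let $\M$ be the set of integer
powers of two between $e^{4ns}/Vol(10nD^n)$ and $2e^{4ns}/Vol(D^n)$,
so that $\# \M \leq C n \log n$. We take
$$ N = \left\lceil \tau^{-2} \log \left( 20 \cdot \#\Q \cdot \#\M
   \right) \right\rceil $$
points $X_1,...,X_N$, and compute
$$ W = \max_{q \in \Q, \, M \in \M} \left[ \frac{1}{N} \sum_{j=1}^N
   \min \{ q(X_j), M \} - M \tau \right]. $$
Our estimate is $V = 1/W$, or $V = 1$ if $W \leq 0$.

\smallskip By Hoeffding's inequality and a union bound, with
probability at least $9/10$,
\begin{equation}
 \left| \frac{1}{N} \sum_{j=1}^N \min \{ q(X_j), M \}
 - \frac{1}{Vol(K)} \int_K \min \{ q, M \} \right| \leq M\tau
 \ \ \ \text{for all} \ q \in \Q, M \in \M. \label{eq_hoeffding}
\end{equation}
Assume (\ref{eq_hoeffding}). Then $W \leq 1/Vol(K)$, since each $q$
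has integral one. In the other direction, choose $q$ by Theorem
\ref{thm_core}, and choose $M \in \M$ with
$e^{4ns} \leq M \cdot Vol(K) \leq 2 e^{4ns}$. Then
$$ W \geq \frac{1-\delta}{Vol(K)} - 2M\tau \geq
   \frac{1 - \eps/2}{Vol(K)} \geq \frac{e^{-\eps}}{Vol(K)}. $$
Therefore $Vol(K) \leq V \leq e^{\eps} Vol(K)$.

\smallskip It remains to bound $N$. In the notation of Theorem
\ref{thm_core}, $L \leq \log(120 n^3/\eps) \leq 4k$, and hence
$k \leq d \leq 5k/s = 5\sqrt{nk/\Lambda} \leq n$. Consequently,
$$ \log \binom{n+d}{d} \leq d \log \frac{2en}{d} \leq C d \Lambda
   \leq C^{\prime} \sqrt{nk\Lambda}. $$
Moreover, $ns = \sqrt{nk\Lambda}$ and $k \leq \sqrt{nk\Lambda}$. It
follows that $\log (N + Cn^4) \leq C^{\prime\prime} \sqrt{nk\Lambda}$.
This is the right-hand inequality in (\ref{eq_main}), and the bound
for $N(n,1/n)$ is the case $k = 2 \log n$. \hfill $\square$

\section{Convex bodies with almost spherical samples}
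\label{section4}

From now on $n$ exceeds a large universal constant. We fix two
parameters,
\begin{equation}
 25 \log n \leq m \leq \frac{n}{100} \ \ \ \text{and} \ \ \
 0 < w \leq \frac{1}{32}. \label{eq_parameters}
\end{equation}
We will make about $e^m$ cuts in the unit ball, and prescribe their
effect in the shell $1 - w \leq |x| \leq 1$. A smooth function $\Phi$
on $[1-w,1]$ is called a \emph{profile} if $\log \Phi$ is convex and
\begin{equation}
 e^{-m} \leq \Phi \leq \frac{nw}{2}, \ \ \ \ \ \
 (\log \Phi)^{\prime} \geq 100 m. \label{eq_profile}
\end{equation}

\begin{lemma} For any profile $\Phi$ there is a concave,
non-increasing function $b : [0,1] \rightarrow (0,1)$, constant on
$[0,1-w]$, such that
\begin{equation}
 \Phi(r) = e^m \, \Psi \left( b(r)/r \right) \label{eq_b}
\end{equation}
for all $1 - w \leq r \leq 1$. \label{lem_b}
\end{lemma}

\emph{Proof:} Since $e^{-2m} \leq e^{-m} \Phi < 1/2$, there is a unique
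$t(r) \in (0,1)$ with $\Psi(t(r)) = e^{-m}\Phi(r)$, and $t$ is smooth.
The function $\log \Psi$ is concave and decreasing on $[0,1)$, and so
is its inverse. As $\log \Phi$ is convex and increasing, $t$ is
concave and decreasing. Define $b(r) = r t(r)$ on $[1-w,1]$. Then
$b^{\prime\prime} = 2t^{\prime} + r t^{\prime\prime} \leq 0$.
Furthermore, by Lemma \ref{lem_cap}(ii) and (\ref{eq_profile}),
$$ b^{\prime} = t - r \, (\log \Phi)^{\prime} \, \frac{\Psi(t)}{p(t)}
   \leq t - \frac{1}{2} \cdot 100 m \cdot \frac{t}{50m} = 0. $$
Extending $b$ by the constant $b(1-w)$ to $[0,1-w]$ preserves both
concavity and monotonicity. \hfill $\square$

\smallskip We use (\ref{eq_b}) to extend $\Phi$ to $[0,1]$, with
$\Phi(0) = 0$. The extension is non-decreasing, since $b(r)/r$ is
decreasing. Let $\Pi$ be a Poisson point process on $S^{n-1}$ with
intensity $e^m \sigma$. The \emph{random body of the profile $\Phi$} is
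$$ K = \left\{ x \in D^n \, ; \, \langle x, \theta \rangle \leq b(|x|)
   \ \text{for all} \ \theta \in \Pi \right\}. $$
The function $x \mapsto b(|x|)$ is continuous and concave on $D^n$, by
Lemma \ref{lem_b}. Hence $K$ is compact and convex. It contains
$b(1) D^n$, so it is a convex body.

\smallskip For $x \in D^n$ consider the cap
$C_x = \{ \theta \in S^{n-1} ; \langle x,\theta \rangle > b(|x|) \}$.
Then $x \in K$ if and only if $\Pi$ has no point in $C_x$. Since
$e^m \sigma(C_x) = \Phi(|x|)$, this happens with probability
$e^{-\Phi(|x|)}$. Denote
$$ Z = \EE \, Vol(K) = \int_{D^n} e^{-\Phi(|x|)} dx, $$
and let $\nu$ be the radial probability measure on $D^n$ with density
$e^{-\Phi(|x|)}/Z$. By a \emph{sample of size $N$} we mean the result
of drawing $K$ once, and then drawing $N$ independent uniform points
from it.

\begin{proposition} Let $\Phi$ be a profile, and let $K, Z, \nu$ be as
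above. Then,
\begin{enumerate}
\item[(i)] $\displaystyle \nu \{ x ; |x| < 1 - w \} \leq e^{-nw/2}$.
\item[(ii)] $\displaystyle \EE \left( Vol(K)/Z - 1 \right)^2 \leq
3 e^{-m/5}$.
\item[(iii)] For any $N \geq 1$, the law of a sample of size $N$ is
within total-variation distance $3N^2 e^{-m/5}$ of $\nu^{\otimes N}$.
\end{enumerate} \label{prop_spherical}
\end{proposition}

The proof rests on the fact that prescribing a few points of $K$ has
almost no effect on its volume, wherever these points are.

\begin{lemma} Let $1 \leq N \leq e^{m/5}$ and let
$x_1,...,x_N \in D^n \setminus \{0\}$. Then
$$ \EE \left[ \, Vol(K) \ \big| \ x_1,...,x_N \in K \, \right] \leq
   \left( 1 + 3N e^{-m/5} \right) Z. $$ \label{lem_conditional}
\end{lemma}

\emph{Proof:} Write $\hat{x} = x/|x|$. We first claim that
\begin{equation}
 e^m \sigma(C_x \cap C_y) \leq e^{-m/5} \ \ \ \text{whenever} \ \ \
 \langle \hat{x}, \hat{y} \rangle \leq 1/4. \label{eq_overlap}
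\end{equation}
Indeed, $b(r)/r \geq b(1)$ for $0 < r \leq 1$. Thus any
$\theta \in C_x \cap C_y$ satisfies
$\langle \hat{x} + \hat{y}, \theta \rangle > 2b(1)$, while
$|\hat{x} + \hat{y}| \leq \sqrt{5/2} \leq 8/5$. By Lemma
\ref{lem_cap}(i),
$$ e^m \sigma(C_x \cap C_y) \leq e^m \Psi \left( \tfrac{5}{4} b(1)
   \right) \leq e^m \left( 2 e^{-m} \Phi(1) \right)^{5/4}
   \leq n^{5/4} e^{-m/4}, $$
and (\ref{eq_overlap}) follows since $m \geq 25 \log n$.

\smallskip Let $B = C_{x_1} \cup ... \cup C_{x_N}$. Given that
$x_1,...,x_N \in K$, the process $\Pi$ is a Poisson process of
intensity $e^m\sigma$ on $S^{n-1} \setminus B$. The conditional
expectation in the lemma therefore equals
\begin{equation}
 \int_{D^n} \exp \left( -e^m \sigma(C_y \setminus B) \right) dy
 = Z \int_{D^n} \exp \left( e^m \sigma(C_y \cap B) \right) d\nu(y).
 \label{eq_palm}
\end{equation}
If $\langle \hat{x}_j, \hat{y} \rangle \leq 1/4$ for all $j$, then by
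(\ref{eq_overlap}) the last integrand is at most
$\exp(N e^{-m/5}) \leq 1 + 2N e^{-m/5}$. Since $\nu$ is radial, the set
of the remaining points $y$ has measure at most $N e^{-n/32}$,
according to (\ref{eq_cap}). On this set we bound the integrand by
$e^{\Phi(1)} \leq e^{nw/2} \leq e^{n/64}$. Hence (\ref{eq_palm}) is at
most $Z (1 + 2Ne^{-m/5} + N e^{-n/64})$, and
$e^{-n/64} \leq e^{-m/5}$. \hfill $\square$

\smallskip \emph{Proof of Proposition \ref{prop_spherical}:} Since
$0 \leq \Phi \leq nw/2$, the density of $\nu$ is at most
$e^{nw/2}/Vol(D^n)$. Together with $(1-w)^n \leq e^{-nw}$, this proves
(i). The case $N = 1$ of Lemma \ref{lem_conditional} gives
$$ \EE \, Vol(K)^2 = \int_{D^n} Prob \{ x \in K \} \,
   \EE \left[ Vol(K) \, | \, x \in K \right] dx
   \leq (1 + 3e^{-m/5}) Z^2, $$
which is (ii).

\smallskip In proving (iii) we may assume that $N \leq e^{m/5}$. The
density of a sample of size $N$ at a point
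$(x_1,...,x_N) \in (D^n)^N$ is
$$ Prob \{ x_1,...,x_N \in K \} \cdot
   \EE \left[ \, Vol(K)^{-N} \ \big| \ x_1,...,x_N \in K \, \right]. $$
The first factor equals $\exp(-e^m \sigma(\bigcup_j C_{x_j}))$, which
is at least $\prod_j e^{-\Phi(|x_j|)}$. By Jensen's inequality and
Lemma \ref{lem_conditional}, the second factor is at least
$$ Z^{-N} (1 + 3Ne^{-m/5})^{-N} \geq Z^{-N} (1 - 3N^2 e^{-m/5}). $$
Thus the density of the sample is almost everywhere at least
$1 - 3N^2e^{-m/5}$ times that of $\nu^{\otimes N}$, and (iii) follows.
\hfill $\square$

\section{Lower bounds} \label{section5}

Adding a constant to a profile changes the volume of the random body,
but it does not change the conditional law of $\nu$ on the shell. The
conditions in the next proposition guarantee that the sum is again a
profile, and that the sample stays in the shell.

\begin{proposition} Let $n \geq C$, let $m$ and $w$ satisfy
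(\ref{eq_parameters}), and let $\Delta > 0$. Assume that
\begin{equation}
 \Delta \geq e^{-m/20}, \ \ \ \ \ 4 \Delta e^{200 m w} \leq nw,
 \label{eq_delta}
\end{equation}
and also that $nw \geq m$. Then $N(n,\Delta/4) > e^{m/20}$.
\label{prop_two}
\end{proposition}

\emph{Proof:} For $1 - w \leq r \leq 1$ define
\begin{equation}
 \Phi_1(r) = \Delta e^{200 m (r - 1 + w)}, \ \ \ \ \ \
 \Phi_2(r) = \Phi_1(r) + \Delta. \label{eq_two}
\end{equation}
Both functions are log-convex, and by (\ref{eq_delta}) their values lie
in $[e^{-m}, nw/2]$. We have $(\log \Phi_1)^{\prime} = 200m$, and
$(\log \Phi_2)^{\prime} \geq 100m$ because $\Phi_1 \geq \Delta$. Hence
both are profiles. Let $K_i, Z_i, \nu_i$ be the objects associated
with $\Phi_i$ in Section \ref{section4}.

\smallskip The densities of $\nu_1$ and $\nu_2$ are proportional on
the shell $S = \{ 1 - w \leq |x| \leq 1 \}$. By Proposition
\ref{prop_spherical}(i), each of these measures gives $S$ mass at
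least $1 - e^{-m/2}$. Therefore
$d_{TV}(\nu_1,\nu_2) \leq 2e^{-m/2}$. Let $N \leq e^{m/20}$, and let
$\mu_i$ be the law of a sample of size $N$ from $K_i$. According to
Proposition \ref{prop_spherical}(iii),
\begin{equation}
 d_{TV}(\mu_1,\mu_2) \leq 6N^2 e^{-m/5} + 2N e^{-m/2}
 \leq 8 e^{-m/10}. \label{eq_close}
\end{equation}

The volumes, however, are different. We have
$$ Z_1 \geq \int_S e^{-\Phi_1(|x|)} dx = e^{\Delta} Z_2 \, \nu_2(S)
   \geq e^{\Delta} (1 - e^{-m/2}) Z_2, $$
and so $\log Z_1 - \log Z_2 > 3\Delta/4$. Thus the two intervals
$I_i = [\log Z_i - 3\Delta/8, \, \log Z_i + 3\Delta/8]$ are disjoint.
By Proposition \ref{prop_spherical}(ii) and Chebyshev's inequality,
\begin{equation}
 Prob \left\{ \left| \log \frac{Vol(K_i)}{Z_i} \right| >
 \frac{\Delta}{8} \right\} \leq
 \frac{C e^{-m/5}}{\min \{ \Delta, 1 \}^2} \leq C e^{-m/10}.
 \label{eq_volume}
\end{equation}
Suppose that an estimator $V$ based on $N$ points has accuracy
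$\Delta/4$. Apply it to a sample from $K_i$. By (\ref{eq_volume}),
$$ \mu_i \{ \log V \in I_i \} \geq 2/3 - Ce^{-m/10}
   \ \ \ \ \ (i = 1,2). $$
As $I_1$ and $I_2$ are disjoint,
$d_{TV}(\mu_1,\mu_2) \geq 1/3 - 2Ce^{-m/10}$. This contradicts
(\ref{eq_close}) when $n$ is large, because $m \geq 25 \log n$.
\hfill $\square$

\smallskip \emph{Proof of the lower bound in Theorem \ref{thm_main}:}
By the choice of the constants in the theorem, we may assume that
$\log n \leq k \leq 10^{-6} n$. Set
$$ m = \frac{\sqrt{nk}}{50}, \ \ \ \ \ w = \frac{m}{n},
   \ \ \ \ \ \Delta = 4\eps. $$
For large $n$ the conditions (\ref{eq_parameters}) hold, and $nw = m$.
Since $k \leq m/20$, we have $\Delta \geq e^{-k} \geq e^{-m/20}$.
Finally, $200mw = 0.08 k$, and hence
$$ 4\Delta e^{200mw} = 16 \eps (n/\eps)^{0.08} \leq 16 n^{0.08}
   \leq m = nw. $$
Proposition \ref{prop_two} gives $\log N(n,\eps) \geq \sqrt{nk}/1000$.
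The bound for $N(n,1)$ is the case $k = \log n$. \hfill $\square$

\smallskip For the two remaining theorems we are given $N \geq n$, and
we choose
\begin{equation}
 m = 25 \log N, \ \ \ \ \ w = \frac{1}{200m}, \ \ \ \ \
 \Delta = \frac{nw}{4e} = \frac{c^{\prime} n}{\log N}.
 \label{eq_choice}
\end{equation}
If $N \leq e^{cn}$ for a sufficiently small $c$, then $\Delta \geq 10$,
and both (\ref{eq_parameters}) and (\ref{eq_delta}) hold. Note also
that $N + 1 \leq e^{m/20}$.

\smallskip \emph{Proof of Theorem \ref{thm_few}:} When
$N \leq e^{c\sqrt{n}}$ we have $200m^2 \leq n$, that is, $nw \geq m$.
By Proposition \ref{prop_two}, no estimator based on $N$ points has
accuracy $\Delta/4$. \hfill $\square$

\smallskip \emph{Proof of Theorem \ref{thm_shape}:} We use the
parameters (\ref{eq_choice}) and the single profile $\Phi = \Phi_1$
from (\ref{eq_two}), with its associated $K, Z$ and $\nu$. Recall that
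$\Phi \geq \Delta \geq 10$ on the shell $S$, and that
$\nu(S) \geq 1 - e^{-nw/2} \geq 0.99$. By Proposition
\ref{prop_spherical}, a sample of size $N+1$ is within distance $0.01$
of $\nu^{\otimes (N+1)}$, and $Vol(K) \leq 4Z/3$ with probability at
least $0.99$.

\smallskip Suppose that a procedure as in (i) exists. Compute $\hat{K}$
from the first $N$ points, and consider the event
$$ \left\{ \, Vol(\hat{K}) \leq 2Z \ \ \text{and} \ \
   X_{N+1} \in \hat{K} \, \right\}. $$
For a sample from $K$ its probability is at least
$(2/3 - 0.01)/2 > 0.3$. On the other hand, the density of $\nu$ on $S$
is at most $e^{-\Delta}/Z$. Under $\nu^{\otimes (N+1)}$ the event
thus has probability at most $0.01 + 2e^{-\Delta} < 0.1$. This
contradiction proves (i).

\smallskip For (ii), let us verify that the density of $\nu$ is
log-concave. It suffices to show that the extended, non-decreasing
function $\Phi$ is convex on $[0,1]$. This is clear on $[1-w,1]$. For
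$0 < r < 1-w$, write $b_0 = b(1-w)$ and $t = b_0/r$. Then by
(\ref{eq_b}),
$$ \Phi^{\prime}(r) = e^m \, t^2 p(t) / b_0. $$
Here $\Psi(t) \leq n e^{-m} \leq n^{-24}$, whereas $\Psi(2/\sqrt{n})$
tends to a positive limit as $n \rightarrow \infty$. Hence
$t \geq 2/\sqrt{n}$. The function $t^2 p(t)$ is non-increasing for
$t^2 \geq 2/(n-1)$, so $\Phi^{\prime}$ is non-decreasing on $(0,1-w)$.
At $r = 1-w$ the derivative of $b$ can only jump downwards, and by
(\ref{eq_b}) the derivative of $\Phi$ can only jump upwards. Thus
$\Phi$ is convex.

\smallskip The entropy of $\nu$ equals
$$ \log Z + \int \Phi(|x|) d\nu(x) \geq \log Z + 0.99 \Delta. $$
The entropy of the uniform density on $K$ is $\log Vol(K)$, which is at
most $\log Z + \Delta/8$ with probability at least $0.99$. Consider a
procedure whose error is at most $\Delta/4$ with probability $2/3$.
Its output exceeds $\log Z + \Delta/2$ with probability at least $2/3$
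under $\nu^{\otimes N}$, and with probability at most $1/3 + 0.01$ for
a sample from $K$. This is impossible, since the two laws are within
distance $0.01$. \hfill $\square$

\smallskip \emph{Remarks.}
\begin{enumerate}
\item The lower bounds use only total-variation distances, so they
apply to randomized estimators too.
\item The upper bound counts points only. Our estimator searches
through the entire family $\Q$, and we do not know whether running
time $\exp(n^{1/2+o(1)})$ is possible.
\item The factor $\sqrt{\log(n/k)}$ in (\ref{eq_main}) arises because
the polynomials of degree $d$ form a space of dimension roughly
$(n/d)^d$, rather than $e^{Cd}$. It would be interesting to remove it,
and also to decide whether the error $n/\log N$ in Theorem
\ref{thm_few} is essentially optimal throughout its range.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BR} Baldin, N., Rei\ss, M.: Unbiased estimation of the volume
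of a convex body. Stochastic Process. Appl. 126 (2016).

\bibitem{ball} Ball, K.: An elementary introduction to modern convex
geometry. In: Flavors of Geometry, MSRI Publ. 31, Cambridge Univ.
Press (1997).

\bibitem{BCGTT} Bonnet, G., Chasapis, G., Grote, J., Temesvari, D.,
Turchi, N.: Threshold phenomena for high-dimensional random polytopes.
Commun. Contemp. Math. 21 (2019).

\bibitem{DFK} Dyer, M., Frieze, A., Kannan, R.: A random
polynomial-time algorithm for approximating the volume of convex
bodies. J. ACM 38 (1991).

\bibitem{eldan} Eldan, R.: A polynomial number of random points does
not determine the volume of a convex body. Discrete Comput. Geom. 46
(2011).

\bibitem{GR} Goyal, N., Rademacher, L.: Learning convex bodies is
hard. Proc. 22nd Conference on Learning Theory (2009).

\bibitem{janson} Janson, S.: Gaussian Hilbert Spaces. Cambridge Univ.
Press (1997).

\bibitem{KLS} Kannan, R., Lov\'asz, L., Simonovits, M.: Isoperimetric
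problems for convex bodies and a localization lemma. Discrete Comput.
Geom. 13 (1995).

\bibitem{klartag} Klartag, B.: A central limit theorem for convex
sets. Invent. Math. 168 (2007).

\bibitem{KL} Klartag, B., Lehec, J.: Affirmative resolution of
Bourgain's slicing problem using Guan's bound. Geom. Funct. Anal. 35
(2025).

\bibitem{KOS} Klivans, A., O'Donnell, R., Servedio, R.: Learning
geometric concepts via Gaussian surface area. Proc. 49th IEEE
Symposium on Foundations of Computer Science (2008).

\bibitem{knothe} Knothe, H.: Contributions to the theory of convex
bodies. Michigan Math. J. 4 (1957).

\bibitem{nazarov} Nazarov, F.: On the maximal perimeter of a convex
set in $\RR^n$ with respect to a Gaussian measure. In: Geometric
Aspects of Functional Analysis, Lecture Notes in Math. 1807, Springer
(2003).

\bibitem{prekopa} Pr\'ekopa, A.: On logarithmic concave measures and
functions. Acta Sci. Math. (Szeged) 34 (1973).

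\end{thebibliography}

\end{document}
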